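\documentclass[12pt,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thmA}{Theorem A}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\HH}{\mathcal H}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\id}{\operatorname{id}}

\begin{document}
\title{Quenched linear and higher-order response\\ near Anosov flows in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider random compositions of diffeomorphisms close to the time-one map of an Anosov flow. Such systems are partially hyperbolic, and their centre direction need not be isometric. We prove that, for an open and dense set of smooth transitive Anosov flows in any dimension, all of these compositions lose memory at a uniform exponential rate. We deduce that they have physical equivariant measures with quenched response of any prescribed order, and that the linear response is given by Ruelle's formula. Nothing is assumed about the driving system, an invariant volume, or the regularity of the invariant foliations.
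\end{abstract}

\section{Introduction}

This paper concerns the response of a chaotic flow to forcing that depends on time. Let $M$ be a closed connected Riemannian manifold with normalised volume $m$, let $\sigma$ be an invertible map of a set $\Omega$, and let $\TT_\epsilon:\Omega\to\mathrm{Diff}^\infty(M)$, $\epsilon\in[-1,1]$, be a family of random maps. We write
\[
\TT^{(n)}_{\epsilon,\omega}=\TT_{\epsilon,\sigma^{n-1}\omega}\circ\dots\circ\TT_{\epsilon,\omega}.
\]
Probability measures $\mu_{\epsilon,\omega}$ are \emph{equivariant} if $\TT_{\epsilon,\omega}$ sends $\mu_{\epsilon,\omega}$ to $\mu_{\epsilon,\sigma\omega}$, and \emph{physical} if they describe the time averages of $m$-typical orbits. The quenched response problem asks whether physical equivariant measures are smooth in $\epsilon$ for fixed $\omega$.

For deterministic uniformly hyperbolic systems the answer is classical (see \cite{Ba} for a survey). Anosov diffeomorphisms are treated in \cite{Ru1,GL}, and autonomous perturbations of Anosov flows in \cite{Ru2,BL}. Time-dependent forcing of a flow leaves this class. Even periodic forcing produces a diffeomorphism near the time-one map, which is only partially hyperbolic and may contract or expand the flow direction. Dolgopyat \cite{Do2} proved differentiability \emph{at} the unperturbed map when the flow mixes rapidly. Zhang \cite{Zh} obtained smooth response on open sets of partially hyperbolic endomorphisms of the two-torus, and showed that response can fail for partially hyperbolic diffeomorphisms. Recently Tsujii and Zhang \cite{TZ2} proved exponential convergence to a unique physical measure for all diffeomorphisms near the time-one map of a generic volume-preserving Anosov flow in dimension three.

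For random systems, quenched response is known for expanding maps \cite{SR,DGS}, for Anosov maps near a fixed one \cite{DS,CN}, and for certain skew products \cite{CN,DH}. Crimmins and Nakano \cite{CN} reduce the problem to uniform exponential mixing together with the hypotheses of Gou\"ezel--Keller--Liverani perturbation theory. Their partially hyperbolic examples are U(1) extensions of expanding circle maps, which they present as models of hyperbolic flows. The perturbations there preserve the U(1) structure, so the centre stays isometric.

Our contribution is to treat the flows themselves, in every dimension and under arbitrary small perturbations.

\begin{thmA}
The space of transitive $C^\infty$ Anosov vector fields on $M$ contains an open and dense set $\mathcal G$ with the following property. For $X\in\mathcal G$ and $N\ge1$ there are $r\in\mathbb N$, constants $C,\gamma>0$ and a $C^r$-neighbourhood $\mathcal O\subset\mathrm{Diff}^\infty(M)$ of the time-one map of $X$ such that, for every $(\Omega,\sigma)$:
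\begin{enumerate}
\item[(a)] Every $\TT:\Omega\to\mathcal O$ has a unique equivariant family $\{\mu_\omega\}$ such that, for all $\omega$, $n$ and $\phi,\rho\in C^r(M)$,
\begin{equation}\label{eq:mix}
\Big|\int\phi\circ\TT^{(n)}_\omega\,\rho\,dm-\mu_{\sigma^n\omega}(\phi)\int\rho\,dm\Big|\le Ce^{-\gamma n}\|\phi\|_{C^r}\|\rho\|_{C^r}.
\end{equation}
The same estimate holds with $\mu_\omega$ in place of $m$. The family is physical: for every $\omega$, for $m$-a.e.\ $z$, and for all continuous $\phi$,
\[
\frac1n\sum_{i<n}\big(\phi(\TT^{(i)}_\omega z)-\mu_{\sigma^i\omega}(\phi)\big)\to0.
\]
\item[(b)] Suppose $\TT_\epsilon:\Omega\to\mathcal O$, and that the maps $(\epsilon,z)\mapsto\TT_{\epsilon,\omega}(z)$ are smooth and bounded in $C^r$ uniformly in $\omega$. Then $\epsilon\mapsto\mu_{\epsilon,\omega}(\phi)$ is $C^N$ on $[-1,1]$, with norm $O(\|\phi\|_{C^r})$ uniformly in $\omega$. With $Y_\omega=\partial_\epsilon\TT_{\epsilon,\omega}\circ\TT_{\epsilon,\omega}^{-1}$ we have the exponentially convergent series
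\begin{equation}\label{eq:ruelle}
\partial_\epsilon\mu_{\epsilon,\omega}(\phi)=\sum_{n\ge0}\int Y_{\sigma^{-n-1}\omega}\big(\phi\circ\TT^{(n)}_{\epsilon,\sigma^{-n}\omega}\big)\,d\mu_{\epsilon,\sigma^{-n}\omega}.
\end{equation}
\end{enumerate}
Moreover, $\mathcal G$ meets the volume-preserving Anosov vector fields in a dense subset of them.
\end{thmA}

If $\TT$ is measurable then so is $\omega\mapsto\mu_\omega$. Taking $\Omega=\mathbb Z$ covers all sequences in $\mathcal O$, and hence all time-dependent vector fields near $X$. Taking $\Omega$ to be a point shows that every $f\in\mathcal O$ has an exponentially mixing physical measure with basin of full volume, and that this measure has $C^N$ response throughout $\mathcal O$. This extends the exponential convergence theorem of \cite{TZ2}, for smooth flows, to all dimensions and to dissipative flows. The theorem has two limitations. The neighbourhood $\mathcal O$ depends on $N$. Also, the condition we use to produce elements of $\mathcal G$ fails for contact flows, so we reach generic flows near a geodesic flow but make no claim about the geodesic flow itself.

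The strategy is to regard time as a centre variable. The forced flow then becomes an autonomous skew product over a subshift, and we prove that its transfer operator damps each high time-frequency $b$ by a power of $b$. The cancellation mechanism is Dolgopyat's \cite{Do1}, arranged as an induction on scales as in \cite{DJ}. The use of \emph{templates}, which record how stable leaves vary along an unstable leaf, comes from Tsujii \cite{Ts} and Tsujii--Zhang \cite{TZ1}. Their analysis rests on normal forms for one-dimensional leaves. In higher dimensions the contraction is not conformal, and such normal forms are in general unavailable. We replace them with a volume count in a space of polynomials (Lemma \ref{lem:reg}), which shows that along \emph{every} orbit most scales behave as if a normal form existed. Response then follows by interpolating between loss of memory and a rough bound on parameter derivatives.

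Section \ref{s:pre} sets up the coding and the nondegeneracy condition. Section \ref{s:mem} proves uniform loss of memory, and Section \ref{s:app} deduces Theorem A. Appendix \ref{s:gen} shows that nondegeneracy is dense.

\section{Preliminaries}\label{s:pre}

We use the following conventions.
\begin{enumerate}
\item $X$ is a transitive $C^\infty$ Anosov vector field with flow $\varphi^t$ and strong bundles of dimensions $d_u,d_s$.
\item A time-dependent vector field $X_t$, with flow $\Phi^{s,t}$, is \emph{close to $X$} if $X_t-X$ is small in $C^r(M\times\R)$. The order $r$ and the smallness are chosen after all other constants. The letter $\delta$ denotes quantities that become as small as we like by this choice.
\item The constants $C,c>0$ may change from line to line. They do not depend on $X_t$, on symbolic sequences, on times, or on frequencies.
\item For a real function $g$ on a set $I$ we put $\|g\|_I=\sup_Ig-\inf_Ig$.
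\end{enumerate}

\subsection{Time-dependent flows and their coding}

A diffeomorphism near $\varphi^1$ has the form $\varphi^1\circ\exp Y$ for a small vector field $Y$. It is the endpoint of the isotopy $\varphi^t\circ\exp(\chi(t)Y)$, where $\chi$ equals $0$ near $t=0$ and $1$ near $t=1$. Thus every sequence of diffeomorphisms near $\varphi^1$ equals $(\Phi^{n,n+1})_n$ for some $X_t$ close to $X$.

Fix a Markov family for $X$ with a topologically mixing subshift \cite{Bo}. Its rectangles are the closures of their interiors, and they lie in much larger smooth transversal discs $S_a$. We write $x=(\dots,x_{-1},x_0)$ for pasts and $y=(y_0,y_1,\dots)\in\Sigma^+$ for futures, and we pair them only when $x_0=y_0$. A cylinder of \emph{depth} $n$ fixes the symbols up to index $n$ (or $-n$). For $\theta\in(0,1)$ we put $d(y,y')=\theta^n$, where $n$ is the depth of the smallest cylinder containing $y$ and $y'$.

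A point $(z,t)\in S_a\times\R$ stands for the orbit of $X_t$ that crosses $S_a$ at $z$ at time $t$. We denote by $F$ any of the transition maps $S_a\times\R\to S_{a'}\times\R$. When $X_t=X$ they act on the time axis by translations. Let $\tau(y)$ be the one-sided roof function of $X$. Let $\pi$ be the Gibbs measure on $\Sigma^+$ corresponding to the SRB measure of $X$, and let $p(ay)>0$ be its backward transition probabilities, so that $\sum_ap(ay)=1$.

For $h:\Sigma^+\to H^s(\R)$ we set
\[
|h|_s=\sup_y\|h(y)\|_{H^s},\qquad [h]=\sup_{y\ne y'}\frac{\|h(y)-h(y')\|_{L^2}}{d(y,y')},\qquad \|h\|=|h|_1+[h].
\]
The next proposition collects the standard structure.

\begin{proposition}\label{prop:model}
There is $\theta\in(0,1)$, which can be kept fixed for all vector fields near $X$, such that for every $r$ and every $X_t$ close enough to $X$ the following hold.
\begin{enumerate}
\item[(M1)] The points whose backward orbit follows the past $x$ form a plaque $W^{cu}_x$, which is a graph over the product of a $d_u$-disc with $\R$. It has a $C^r$ foliation by strong unstable leaves, which $F^{-n}$ contracts by $C\theta^n$. Symmetrically there are plaques $W^{cs}_y$ foliated by strong stable leaves. The centre curve $W^c_{xy}=W^{cu}_x\cap W^{cs}_y$ is a graph over the time axis. The plaques and their foliations are uniformly bounded in $C^r$, are $C\theta^n$-close in $C^r$ when their codes agree to depth $n$, and tend uniformly in $C^r$ to those of $X$ as $X_t\to X$.
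\item[(M2)] Fix a reference past $x(a)$ for each symbol $a$. Label a point of $W^c_{xy}$ by the time coordinate of the point of $W^c_{x(y_0)y}$ on its strong stable leaf. Then $F$ induces a map $G(ay,t)=(y,g_{ay}(t))$ of $\Sigma^+\times\R$. Sliding along the strong unstable leaves of $W^{cu}_x$ gives diffeomorphisms $U_x(y,y')$ from labels over $y$ to labels over $y'$. They are equivariant under $G$ and satisfy $\|U_x(y,y')-\id\|_{C^r}\le Cd(y,y')$.
\item[(M3)] Volume on the reference plaques, multiplied by a fixed positive Lipschitz function of $y$, defines a measure $\nu$ on $\Sigma^+\times\R$. The transfer operator of $G$ with respect to $\nu$ is
\begin{equation}\label{eq:L}
\LL h(y)=\sum_ap(ay)A_{ay}h(ay),\qquad A_yu=w_y\cdot u\circ g_y^{-1}.
\end{equation}
The functions $g_y-\id-\tau(y)$ and $w_y-1$ have $C^r$ norms at most $\delta$, and they are $\delta$-Lipschitz in $y$ with values in $C^r$.
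\item[(M4)] For $\phi\in C^1(M)$ let $\phi_T(y,t)$ be the value of $\phi$ at time $T$ on the orbit $(y,t)$ of the reference plaque if $t\le T$, and let it be $0$ otherwise. For each $\rho\in C^2(M)$ there is $h$, supported in $\Sigma^+\times[0,C]$, with $\|h\|\le C\|\rho\|_{C^2}$, $\int h\,d\nu=\int\rho\,dm$ and
\[
\Big|\int\phi\circ\Phi^{0,T}\rho\,dm-\int\phi_Th\,d\nu\Big|\le Ce^{-cT}\|\phi\|_{C^1}\|\rho\|_{C^2}\qquad(T\ge0).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
If $X_t$ is close enough to $X$, compositions of a fixed large number of transition maps are normally hyperbolic and centre bunched to any prescribed order. The graph transform and the $C^r$ section theorem \cite[\S\S3--6]{HPS} use only uniform bounds. They give the plaques, and the strong bundle inside each plaque, with uniform $C^{2r}$ bounds. The transforms contract $C^0$ distances at a rate independent of $r$, and their fixed points depend continuously on $X_t$. Interpolation with the $C^{2r}$ bounds gives (M1), with $\theta$ independent of $r$. Item (M2) follows, because the holonomies in it are those of $C^r$ foliations.

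Strong stable holonomy between transversals is absolutely continuous, and its Jacobian is the infinite product of the ratios of the Jacobians of $F$ along forward images \cite{PS}. The $n$th factor is $1+O(\theta^n)$, and its derivatives along centre curves are $O(e^{\delta n})$. After increasing $\theta$, interpolation shows that the product is $C^r$ in $t$ and Lipschitz in $y$. By shadowing, every orbit of $X_t$ follows some itinerary, and two itineraries give the same centre curve only if they give the same orbit of $X$. An ambiguous future eventually enters the boundary of the Markov family, and from then on it omits a fixed word. The cylinders of depth $n$ omitting that word have exponentially small total $\pi$-measure. The volume of a cylinder, per unit of time, is at most $Ce^{\delta n}$ times its $\pi$-measure. Hence ambiguous points form a null set, and a change of variables gives (M3).

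For (M4), a partition of unity reduces us to $\rho$ supported in a small ball. Slice the ball by smooth discs transverse to the strong stable leaves, and project the slices along those leaves into one local centre-unstable leaf at time $0$. The centre curves of this leaf are indexed by a local unstable manifold of $X$. The Markov family therefore cuts the support into boundedly many tiles with null boundaries, each of which flows in bounded time across the full unstable fibre of a rectangle. Push each tile to its section and project it to the reference plaque. The sum of the resulting densities is $h$, and the Jacobian formula bounds $\|h\|$. Mass has been moved only along orbits and local strong stable leaves, which gives the last estimate.
\end{proof}

\subsection{Templates and nondegenerate flows}

Let $W$ be a piece of a strong unstable leaf. A chart $(u,t,s)\in\R^{d_u}\times\R\times\R^{d_s}$ is \emph{adapted} to $W$ if the centre-unstable leaf containing $W$ is $\{s=0\}$ and $W=\{t=0,s=0\}$. A $d_s$-disc through $q\in W$ transverse to $\{s=0\}$ is a graph $(u,t)=(q,0)+\Gamma(s)$ with $\Gamma(0)=0$. Give the components of $\partial^\alpha\Gamma(0)$ the weight $|\alpha|$. For a fixed integer $K$, let $E$ be the finite-dimensional space of polynomials of weight at most $K$ in these variables. A \emph{section} is a map $\psi:W\to E$. We write $\ev\psi(q)$ for the value of $\psi(q)$ on the strong stable leaf through $q$.

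The space $E$ is preserved by changes of adapted chart and by the dynamics. Indeed, such a map has the form $(u,t,s)\mapsto(a(u,t,s),a'(u,t,s))$ with $a'(u,t,0)=0$. In the series $s'=a'((q,0)+\Gamma(s),s)$ the linear term does not involve $\Gamma$, and the coefficients of order $l$ have weight at most $l-1$. The same is then true of the inverse series, so the coefficients of order $l$ of the new graph have weight at most $l$.

Let $(q_i)$ be a forward orbit under $F$. Let $B_i$ be the ball about $q_i$ in its strong unstable leaf, of a fixed radius large enough to contain the unstable fibre of the rectangle. The dynamics transports a section $\psi$ on $B_i$ to a section $Z^l\psi$ on $B_{i+l}$. It fixes the constant section $1$, and $\ev Z^l\psi=\ev\psi\circ F^{-l}$. We write $j^k\psi$ for the $k$-jet of $\psi$ at the centre of the ball.

\begin{lemma}\label{lem:zoom}
There is $C_0$, depending on $K$, with the following property. For each $k_*$ there is $C_*$ such that, for $k<k_*$, for $l$ large, and in the $C^{k_*}$ norm,
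\begin{align}
\|Z^l\psi\|&\le C_*e^{C_0l}\|\psi\|,\label{Z1}\\
\|Z^l\psi\|&\le C_*e^{C_0l}\theta^{kl}\|\psi\|\quad\text{if }j^k\psi=0,\label{Z2}\\
|j^kZ^l\psi|&\ge C_*^{-1}e^{-C_0(k+1)l}|j^k\psi|.\label{Z3}
\end{align}
The same bounds hold modulo constant sections.
\end{lemma}

\begin{proof}
We have $Z^l\psi=\mathsf M\cdot\psi\circ F^{-l}$. All derivatives of $F^{-l}$ along the leaf are $O(\theta^l)$. The matrix $\mathsf M$ is a product of $l$ matrices that are bounded together with their inverses, and at most $k_*$ of the factors are ever differentiated. So $\|\mathsf M^{\pm1}\|_{C^{k_*}}\le C_*e^{C_0l}$. The chain rule gives \eqref{Z1}. If $j^k\psi=0$, then the $j$th derivatives of $\psi$ are $O(\theta^{(k-j)l}\|\psi\|)$ on $F^{-l}B_{i+l}$ for $j\le k$, which gives \eqref{Z2}. For \eqref{Z3}, apply the chain rule to the inverse map, whose $j$th derivatives are at most $C_*e^{C_0jl}$.
\end{proof}

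For $X$ itself, the map $(z,t)\mapsto\varphi^{-t}z$ identifies $S_a\times\R$ locally with $M$ and respects the strong leaves. So these notions make sense on $M$, and Lemma \ref{lem:zoom} also holds with $\varphi^1$ in place of $F$.

\begin{definition}
A \emph{relation} is a section $\psi\not\equiv0$, defined on an open piece of a strong unstable leaf of $X$, with $\ev\psi\equiv0$. We call $X$ \emph{$K$-nondegenerate} if, for some $k$, neither $X$ nor $-X$ has a relation of class $C^k$.
\end{definition}

\begin{proposition}\label{prop:dense}
For every $K$, the $K$-nondegenerate fields are $C^\infty$-dense among transitive Anosov fields, and also among volume-preserving Anosov fields.
\end{proposition}

We postpone the proof to Appendix \ref{s:gen}.

\section{A spectral approach to loss of memory}\label{s:mem}

\subsection{Main result}

Let $e^{C_1}$ bound the Lipschitz constants of the maps $F^{\pm1}$. Fix $\beta\in(0,1/10)$ and an integer $K$ with
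\begin{equation}\label{eq:beta}
\theta^{1/(8\beta)}\le e^{-(3C_1+1)},\qquad K\ge1/(2\beta).
\end{equation}
These choices can be kept fixed for all vector fields near $X$.

\begin{theorem}\label{thm:memory}
Suppose $X$ is $K$-nondegenerate. There are $C,\gamma>0$ such that, for every $X_t$ close to $X$, all $s\in\R$ and $T\ge0$, and all $\rho$ with $\int\rho\,dm=0$,
\[
\Big|\int\phi\circ\Phi^{s,s+T}\rho\,dm\Big|\le Ce^{-\gamma T}\|\phi\|_{C^1}\|\rho\|_{C^2}.
\]
\end{theorem}

We assume for the rest of this section that $X$ is $K$-nondegenerate. Lemmas \ref{lem:poly} and \ref{lem:reg} are stated for futures, and they hold for pasts by reversing time.

\subsection{Regular scales}

Fix a strong unstable leaf $W$ in a plaque $W^{cu}_{x^*}$, with an adapted chart. It meets $W^c_{x^*y}$ in one point $q(y)$, so we may regard $\ev\psi$ as a function of $y$. Let $V$ be the space of sections that are polynomials of degree at most $K$ in $u$.

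\begin{lemma}\label{lem:poly}
Let $x$ agree with $x^*$ to depth $n$, let $I$ be a future cylinder of depth $n$, and let $\zeta$ be a function on $W^{cu}_x$ with bounded $C^{2K+2}$ norm near $W$. Then there is $\psi\in V$ such that
\[
\zeta(\Gamma\cap W^{cu}_x)=\psi(q)(\Gamma)+O(\theta^{Kn})
\]
for every disc $\Gamma$ of bounded $C^{K+1}$ norm through a point $q=q(y)$, $y\in I$.
\end{lemma}

\begin{proof}
The plaque $W^{cu}_x$ is a graph $s=\varsigma(u,t)$ with $\|\varsigma\|_{C^{2K+2}}\le C\theta^n$. Regard $\zeta$ as a function of $(u,t)$. Solve $s(\lambda)=\lambda\varsigma((q,0)+\Gamma(s(\lambda)))$, and expand $\zeta((q,0)+\Gamma(s(\lambda)))$ to order $K$ in $\lambda$. At $\lambda=1$ the remainder is $O(\theta^{Kn})$. By induction, the coefficient of $\lambda^l$ has weight at most $l-1$ in $s(\lambda)$, and weight at most $l$ in the expansion of $\zeta$. We obtain a section with bounded $C^{K+1}$ norm. Since $q(I)$ has diameter $O(\theta^n)$, we may replace this section by its Taylor polynomial at a point of $q(I)$.
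\end{proof}

A cylinder $I$ is \emph{$\Lambda$-regular} if $\|g\|_{I'}\le e^\Lambda\theta^l\|g\|_I$ for all $g\in\ev V$, all $l$, and all subcylinders $I'$ that are $l$ symbols deeper than $I$. Given a future $y$, let $I_i$ be its cylinder of depth $i$ and write $\|g\|_i=\|g\|_{I_i}$. We apply $Z^i$ along the orbit of $q(y)$. In the next lemma, norms and jets of sections are taken modulo constants.

\begin{lemma}\label{lem:reg}
Let $\eta\in(0,1)$, and let $\Lambda$ be large depending on $\eta$. For $X_t$ close to $X$, for $n$ large, and for every $W$ and $y$, there are at most $\eta n/\Lambda$ intervals $[a,a']$, called \emph{gaps}, with \emph{costs} $\lambda\ge a'-a$ of total at most $\eta n$, such that for all $g\in\ev V$:
\begin{enumerate}
\item[(i)] $\|g\|_{a'}\ge e^{-\lambda}\|g\|_a$ for each gap.
\item[(ii)] If $\eta n\le i\le n$ and $[i-1,i]$ is not contained in a gap, then $I_i$ is $\Lambda$-regular and $\|g\|_i\ge e^{-\Lambda}\|g\|_{i-1}$.
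\end{enumerate}
In addition, there is $i\in[n,2n]$ with $\|\ev\psi\|_i\ge c\|Z^i\psi\|_{C^0}$ for all $\psi\in V$.
\end{lemma}

Since $\|g\|_i$ decreases with $i$, items (i) and (ii) imply
\begin{equation}\label{eq:drop}
\|g\|_{i'}\ge e^{-\Lambda(i'-i)-\eta n}\|g\|_i\qquad(\eta n\le i\le i'\le n).
\end{equation}

\begin{proof}
We may assume $C_0\ge1$. Put $\eta'=\eta/(16C_0)$. We will choose $k_*$ first, and then an integer $T$ with $e^T$ much larger than $C_*$. Norms of sections are $C^{k_*}$ norms, and we consider only times $i\in[0,2n]$ that are multiples of $T$.

\emph{Step 1: most times are good.} For $1\le k<k_*$, call $i$ \emph{$k$-bad} if $|j^kZ^i\psi|\le\epsilon_*\|Z^i\psi\|$ for some nonconstant $\psi\in V$. Subtract the Taylor polynomial of $Z^i\psi$ and use \eqref{Z1} and \eqref{Z2}. If $\epsilon_*$ is small enough, depending on $k_*$ and $T$, such a $\psi$ satisfies
\[
\|Z^{i+T}\psi\|\le e^{(C_0+2)T}\theta^{kT}\|Z^i\psi\|.
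\]
Let $k(i)$ be the largest $k$ for which $i$ is $k$-bad, or $0$ if there is none. Let $\mathcal B_i$ be the unit ball of the norm $\|Z^i\psi\|$ on $V/\R$, a space of dimension $N_0$, say. By \eqref{Z1} and the last estimate, $e^{(C_0+2)T}\mathcal B_{i+T}$ contains $\mathcal B_i$ and the points $\pm\theta^{-k(i)T}\psi$ for some $\psi\in\partial\mathcal B_i$. Consider the double cone with these two vertices over the central section of $\mathcal B_i$ parallel to a supporting hyperplane at $\psi$. The central section is the largest of the parallel sections, so
\[
\operatorname{vol}\mathcal B_{i+T}\ge N_0^{-1}e^{-(C_0+2)N_0T}\theta^{-k(i)T}\operatorname{vol}\mathcal B_i .
\]
On the other hand, an element of $V$ is determined by its $K$-jet. So \eqref{Z3} gives $\operatorname{vol}\mathcal B_i\le C e^{C_0(K+1)N_0i}\operatorname{vol}\mathcal B_0$. Taking logarithms, we find that for large $n$
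\[
\sum_{k=1}^{k_*-1}\#\{i:\ i\text{ is $k$-bad}\}=\sum_ik(i)\le C_2n/T,
\]
where $C_2$ depends on neither $k_*$ nor $T$. Choose $k_*>K$ with $\eta'\sum_{k<k_*}1/k>C_2$, and so large that $\pm X$ have no relations of class $C^{k_*-1}$. Then, for some $k<k_*$, at most $\eta'n/(kT)$ times are $k$-bad. Fix this $k$, and call the other times \emph{good}. There is a good time in $[0,\eta n-1]$ and another in $[n,2n]$.

\emph{Step 2: comparison of norms.} We claim that at a good time $i$, for $g=\ev\psi$ and for $I'\subset I_i$ that is $l$ symbols deeper,
\begin{equation}\label{eq:compare}
\|g\|_{I'}\le C\theta^l\|Z^i\psi\|,\qquad \|g\|_i\ge c\|Z^i\psi\|.
\end{equation}
The first bound holds because, by (M1), the points of $F^iq(I')$ and the jets of their stable leaves vary by $O(\theta^l)$.

Suppose the second fails. Then there are fields $X_t$ tending to $X$ and sections of norm $1$, with $k$-jets of size at least $\epsilon_*$, whose evaluations have oscillation tending to $0$ on the unstable fibre of a rectangle. Translate time, subtract constants and pass to a subsequence. By (M1) and the Arzel\`a--Ascoli theorem we obtain a $C^{k_*-1}$ section for $X$ whose evaluation vanishes on such a fibre, and whose $k$-jet is nonzero at a point of the fibre. The fibre is the closure of its interior, so this gives a relation. That contradiction proves \eqref{eq:compare}, and with it the last assertion of the lemma.

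\emph{Step 3: the gaps.} Let $a<a'$ be consecutive good times. By \eqref{eq:compare}, \eqref{Z3} and the goodness of $a$,
\[
\|g\|_{a'}\ge e^{-\lambda}\|g\|_a,\qquad \lambda=C_3+C_0(k+1)(a'-a),
\]
where $C_3$ depends only on $\eta$ and $X$. Take $\Lambda\ge4(C_3+C_0k_*T)$, and declare $[a,a']$ a gap if $\lambda>\Lambda/2$. In a gap we have $a'-a>T$ and $\lambda\le2C_0(k+1)(a'-a)$. Therefore $\lambda$ is at most $8C_0kT$ times the number of bad times inside the gap. The total cost is at most $8C_0\eta'n=\eta n/2$, and there are at most $\eta n/\Lambda$ gaps. If $[a,a']$ is not a gap, then $\|g\|_i$ changes by a factor of at most $e^{\Lambda/2}$ on it. Together with \eqref{eq:compare} at time $a$, this gives (ii) for large $\Lambda$.
\end{proof}

\subsection{Cancellation}

Let $b$ be large. Let $n_1$ be the least integer with $\theta^{n_1}\le b^{-4\beta}$, and put $\ell=b^{-1+\beta}$. Fix a past cylinder $J^0$ and a future cylinder $I^0$, both of depth $n_1$, and points $x^*\in J^0$, $y^*\in I^0$. For $x\in J^0$ and $y,y'\in I^0$ set
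\[
H_x(y,y')=U_{x^*}(y',y^*)\circ U_x(y,y')\circ U_{x^*}(y^*,y).
\]
These are the unstable holonomies of $W^{cu}_x$, after a relabelling that makes those of $W^{cu}_{x^*}$ trivial. We have $H_x(y',y'')\circ H_x(y,y')=H_x(y,y'')$ and
\begin{equation}\label{eq:H}
\|H_x(y,y')-\id\|_{C^2}\le Cd(y,y')\le Cb^{-4\beta}.
\end{equation}
We give futures the law $\pi$. We give pasts the law generated by the probabilities $p$ starting from $y^*$, conditioned on $J^0$. For both laws, every one-symbol extension of a cylinder has conditional probability at least $c$.

\begin{proposition}\label{prop:cancel}
For each $t_0\in\R$ there is a partition of $I^0$ into cylinders $I$, with points $y_I\in I$, such that $\Delta(x,y)=H_x(y,y_I)(t_0)-t_0$ has the following properties on $J^0\times I$. First, $|\Delta|\le\ell$. Second, for all $f\in L^2(J^0)$ and $b^{1-\beta/4}\le|\xi|\le b^{1+\beta/4}$,
\[
\E_{y\in I}\big|\E_x\,e^{i\xi\Delta(x,y)}f(x)\big|^2\le b^{-c}\,\E_x|f|^2 .
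\]
\end{proposition}

\begin{proof}
Let the $I$ be the maximal cylinders on which $|H_x(y,y')(t_0)-t_0|\le\ell$ for all $x\in J^0$ and $y,y'\in I$. Fix $n_2=\lceil C\log b\rceil$ with $C$ so large that $n_2\ge2n_1$ and $\theta^{n_2}\le b^{-3}$. By \eqref{eq:H}, each $I$ has depth at most $n_2$.

\emph{Step 1: approximation by polynomials.} Let $W\subset W^{cu}_{x^*}$ be the strong unstable leaf with label $t_0$. Let $\zeta$ be the function on $W^{cu}_x$ that is constant on strong unstable leaves and equals the label minus $t_0$ over $y'$. Then $H_x(y,y')(t_0)-t_0$ is the value of $\zeta$ where the strong stable leaf through $q(y)$ meets $W^{cu}_x$. By Lemma \ref{lem:poly} and \eqref{eq:beta},
\begin{equation}\label{eq:fut}
y\mapsto H_x(y,y')(t_0)-t_0\quad\text{lies within $Cb^{-2}$ of $\ev V$ on $I^0$.}
\end{equation}
Now reverse time, and use the strong stable leaf through the point of $W^c_{x^*y_I}$ with label $t_0$. Write $V^-$ for the corresponding space of sections. We find that $x\mapsto H_x(y_I,y)(t_0)-t_0$ lies within $Cb^{-2}$ of $\ev V^-$ on $J^0$. For $y\in I$ this function equals $-\Delta+O(b^{-4\beta}\ell)$, by \eqref{eq:H}. Hence there is a function $\Theta$ on $J^0\times I$, locally constant in $y$, such that
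\[
|\Theta-\xi\Delta|\le Cb^{-2\beta},\qquad \Theta(\cdot,y)\in\ev V^-,\qquad \operatorname{dist}(\Theta(x,\cdot),\ev V)\le Cb^{-2\beta}.
\]
It suffices to prove the estimate with $\Theta$ in place of $\xi\Delta$. For cylinders $I'\subset I$ and $J\subset J^0$ put
\[
d_J(y,y')=\|\Theta(\cdot,y)-\Theta(\cdot,y')\|_J,\qquad D(I',J)=\sup_{y,y'\in I'}d_J(y,y').
\]

\emph{Step 2: a lower bound.} We first show that $I\ne I^0$. Take any future in $I^0$, and let $i\in[n_1,2n_1]$ be given by the last assertion of Lemma \ref{lem:reg}. Let $q_i$ be the $i$th image of the corresponding point of $W$, and let $\Gamma$ be its strong stable leaf. Stable fibres of rectangles have diameter at least $c$. So we can choose $x\in J^0$ such that $\Gamma$ meets the $i$th image of $W^{cu}_x$ at a point whose coordinate $s=s_0$ satisfies $|s_0|\ge ce^{-C_1(n_1+i)}$.

Let $\Gamma'$ be obtained from $\Gamma$ by adding $a\langle s,s_0/|s_0|\rangle$ to its $t$-component, where $a$ is a small fixed number. The image plaque is $C^1$-close to $\{s=0\}$, so the intersection point moves by $a|s_0|(\partial_t+o(1))$. The function $\zeta\circ F^{-i}$ is constant on strong unstable leaves and has $t$-derivative at least $ce^{-\delta i}$. By \eqref{eq:beta}, its value therefore changes by at least $cb^{-1/2}$.

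Both discs lie in the stable cone, so their preimages under $F^i$ contain graphs of bounded $C^{K+1}$ norm. Lemma \ref{lem:poly} applies to these preimages, and it gives a section $\psi\in V$ with $\|Z^i\psi\|_{C^0}\ge cb^{-1/2}-Cb^{-2}$ modulo constants. Thus the function in \eqref{eq:fut} has oscillation at least $cb^{-1/2}$ on $I^0$. This is much larger than $\ell$, and so $I\ne I^0$.

By maximality of $I$, some function of the form \eqref{eq:fut} has oscillation greater than $\ell$ on the parent of $I$. Apply Lemma \ref{lem:reg} with $n=n_2$ and with $\eta_1$ so small that $\eta_1n_2\le\min(n_1,\frac\beta8\log b)$. Let $\Lambda_1$ be a corresponding constant. By \eqref{eq:drop}, our function has oscillation at least $c\ell b^{-\beta/8}$ on $I$. By \eqref{eq:H}, so does $\Delta(x,\cdot)$. Since $\Delta(x^*,\cdot)=0$, we get $D(I,J^0)\ge cb^{5\beta/8}$. Now apply \eqref{eq:drop} to pasts. With $c_1=\min\{\beta/(4\Lambda_1),\beta/\log(1/\theta)\}$ we obtain
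\begin{equation}\label{eq:range}
D(I,J)>1\quad\text{for every $J\subset J^0$ of depth at most }n_1+c_1\log b .
\end{equation}

\emph{Step 3: many matched scales.} Apply Lemma \ref{lem:reg} again, to pasts and to futures, with $n=n_2$ and with new parameters $\eta\le\eta_1$ and $\Lambda$. Put $\kappa=e^{-\Lambda}/200$ and $L=\lceil C_4\Lambda\rceil$. Here $C_4$ depends only on $\theta$, and is so large that $4e^\Lambda\theta^L\le\kappa$. We consider the past cylinders of depths $j=n_1,n_1+L,n_1+2L,\dots$ in the range \eqref{eq:range}, and call them \emph{nodes}. The \emph{children} of a node are the nodes it contains at the next such depth. Call $(\hat I,J)$ a \emph{match} if $J$ is a node that has children, both $\hat I\subset I$ and $J$ are $\Lambda$-regular, and
\[
100\kappa\le D(\hat I,J)\le1 .
\]
We claim that, for every $(x,y)\in J^0\times I$, at least $c\log b$ of the nodes containing $x$ are matched with a cylinder containing $y$.

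Write $J_j\ni x$ and $I_i\ni y$ for the cylinders of depths $j$ and $i$. Let $i(j)\le n_2$ be the first $i$ with $I_i\subset I$ and $D(I_i,J_j)\le1$. By \eqref{eq:range} it exceeds the depth of $I$. Suppose that $[j-1,j]$ is not in a past gap and that $[i(j)-1,i(j)]$ is not in a future gap. Then Lemma \ref{lem:reg}(ii) gives regularity of both cylinders and $D(I_{i(j)},J_j)\ge e^{-\Lambda}/2$. So we have a match, unless $J_j$ is the last node.

The past gaps exclude at most $\eta n_2/L+\eta n_2/\Lambda$ nodes. Suppose that two remaining nodes $j<j'$ are excluded by the same future gap $[a,a']$, of cost $\lambda$. We may increase $a$ so that $I_a\subset I$. Since $D(I_{a'},J_j)\le1$, item (i) gives $D(I_a,J_j)\le3e^\lambda$. The regularity of $J_j$ then gives
\[
1<D(I_a,J_{j'})\le3e^{\Lambda+\lambda}\theta^{j'-j}.
\]
So this gap excludes at most $1+C(\Lambda+\lambda)/L$ nodes. In total at most $C_5\eta n_2/L$ nodes are excluded, where $C_5$ depends only on $\theta$. There are at least $c_1\log b/L$ nodes containing $x$, and $c_1$ does not depend on $\eta$. Choosing $\eta$ small proves the claim.

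\emph{Step 4: induction on scales.} For each node $J$ pick $x_J\in J$, and define
\[
f_J(y)=\E_{x\in J}\,e^{i(\Theta(x,y)-\Theta(x_J,y))}f(x),\qquad \varrho_J=2\sup\sum_kd_{J^{(k)}}.
\]
The supremum is over chains $J=J^{(0)}\supset J^{(1)}\supset\cdots$ of successive nodes. Let $\mathcal Q(J)$ be the partition of $I$ into maximal cylinders $I'$ with $D(I',J)\le\kappa$. It refines $\mathcal Q(J')$ for each child $J'$. On each $I'\in\mathcal Q(J)$, let $\mathcal N_J$ be the least constant such that
\[
|f_J(y)|\le\mathcal N_J,\qquad|f_J(y)-f_J(y')|\le\varrho_J(y,y')\mathcal N_J\qquad(y,y'\in I').
\]
We always have $\mathcal N_J^2\le\E_{x\in J}|f|^2$. If $J$ has children $J_k$, with conditional probabilities $p_k$, then
\[
f_J=\sum_kp_kz_k,\qquad z_k=e^{i\alpha_k}f_{J_k},\qquad \alpha_k=\Theta(x_{J_k},\cdot)-\Theta(x_J,\cdot).
\]
Here $|\alpha_k(y)-\alpha_k(y')|\le d_J(y,y')$ and $\varrho_{J_k}+d_J\le\varrho_J$. It follows that $\mathcal N_J\le\bar{\mathcal N}$, where $\bar{\mathcal N}^2=\sum_kp_k\mathcal N_{J_k}^2$.

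Let $(\hat I,J)$ be a match. The regularity of $J$ gives $\varrho_{J_k}\le\kappa d_J$. This has two consequences. First, $\hat I$ lies in one atom of each $\mathcal Q(J_k)$, so $\mathcal N_{J_k}$ is constant on $\hat I$. Second, on $\hat I$ we have $|f_J(y)-f_J(y')|\le\frac35\varrho_J(y,y')\bar{\mathcal N}$. The regularity of $\hat I$ shows that $\hat I$ is a union of atoms of $\mathcal Q(J)$, each at most $L$ symbols deeper.

Choose two pasts in $J$ and two futures in $\hat I$ that nearly attain $D(\hat I,J)$. Let $J_1,J_2$ be the children, and $I_1',I_2'$ the atoms of $\mathcal Q(J)$, that contain them. For all $y_1\in I_1'$ and $y_2\in I_2'$, the numbers $a_k=\alpha_k(y_2)-\alpha_k(y_1)$ then satisfy
\begin{equation}\label{eq:angle}
80\kappa\le|a_1-a_2|\le1 .
\end{equation}
Let $p_*>0$ be a lower bound for the conditional probabilities of extensions by at most $L$ symbols, and put $\eta_*=p_*\kappa^2$. We claim that $|f_J|^2\le(1-\eta_*)\bar{\mathcal N}^2$ throughout $I_1'$ or throughout $I_2'$. Suppose instead that this fails at both $y_1\in I_1'$ and $y_2\in I_2'$. The identity
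\[
\bar{\mathcal N}^2-|f_J|^2=\sum_kp_k(\mathcal N_{J_k}^2-|z_k|^2)+\sum_kp_k|z_k-f_J|^2
\]
shows that, at both points, $|z_k-f_J|\le\kappa\bar{\mathcal N}$ and $\mathcal N_{J_k}\le2\bar{\mathcal N}$. Also $|z_k(y_2)-e^{ia_k}z_k(y_1)|\le\kappa\mathcal N_{J_k}$. Hence
\[
|f_J(y_2)-e^{ia_k}f_J(y_1)|\le4\kappa\bar{\mathcal N}\qquad(k=1,2).
\]
Since $|f_J(y_1)|\ge\bar{\mathcal N}/2$, we get $|e^{ia_1}-e^{ia_2}|\le16\kappa$, contradicting \eqref{eq:angle}.

Let $\mathsf S_J$ be the union of the cylinders matched with $J$. In each maximal such cylinder choose an atom on which the gain above holds, and let $\mathsf G_J$ be the union of the chosen atoms. Then
\[
\mathcal N_J^2\le(1-\eta_*1_{\mathsf G_J})\sum_kp_k\mathcal N_{J_k}^2 .
\]
Iterating, we obtain
\begin{equation}\label{eq:prod}
|f_{J^0}(y)|^2\le\E_x\Big[|f(x)|^2\prod_{J\ni x}\big(1-\eta_*1_{\mathsf G_J}(y)\big)\Big].
\end{equation}
Fix $x$, and let $J'\ni x$ be a child of $J$. The function $(1-\eta_*1_{\mathsf G_J})(1+p_*\eta_*1_{\mathsf S_J})$ is $\mathcal Q(J)$-measurable, and its average on each atom of $\mathcal Q(J')$ is at most $1$. So the product of these functions over all $J\ni x$ has expectation at most $1$. By Step 3, every $y$ lies in at least $c\log b$ of the sets $\mathsf S_J$ with $J\ni x$. The expectation in $y$ of the product in \eqref{eq:prod} is therefore at most $(1+p_*\eta_*)^{-c\log b}$, for every $x$. This proves the proposition.
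\end{proof}

\subsection{High frequencies}

In this subsection $\LL$ is any operator of the form \eqref{eq:L}, with the maps $g_y$ of (M2) and with weights such that $\|w_y-1\|_{C^2}\le\delta$ and $y\mapsto w_y\in C^2$ has Lipschitz constant at most $1$. Each $A_y$ has norm at most $e^\delta$ on $H^s$ for $-1\le s\le2$, and $\|A_y-A_{y'}\|_{H^1\to L^2}\le Cd(y,y')$. Telescoping gives
\begin{equation}\label{eq:LY}
|\LL^nh|_s\le e^{\delta n}|h|_s,\qquad[\LL^nh]\le Ce^{\delta n}\big(\theta^n[h]+|h|_1\big).
\end{equation}

\begin{proposition}\label{prop:high}
There are $c>0$ and integers $n(b)\le C\log b$ such that the following holds for small $\delta$ and large $b$. If $|h|_{-1}\le b^{-1}$, $|h|_2\le b^2$ and $[h]\le b$, then $\|\LL^{n(b)}h\|\le b^{1-c}$.
\end{proposition}

\begin{proof}
By interpolation, $|h|_0\le1$ and $|h|_1\le b$. Let $\vartheta\in[\theta,1)$ be a rate of convergence to $\pi$, on Lipschitz functions, for the Markov operator $k\mapsto\sum_ap(ay)k(ay)$. Let $n$ be the least integer with $\vartheta^n\le b^{-3}$. Then $e^{\delta n}$ is an arbitrarily small power of $b$. The main point is to prove
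\begin{equation}\label{eq:avg}
\E_y\|\LL^nh(y)\|_{L^2}\le b^{-c}.
\end{equation}

Condition on $y\in I^0$. Write $\LL^nh(y)$ as an average over pasts, and condition on the past lying in $J^0$. Let $u_x$ be the contribution of the past $x$ to $\LL^nh(y^*)$, without its probability. Then $\|u_x\|_{H^{\pm1}}\le e^{\delta n}b^{\pm1}$. The backward orbits along $x$ of $(y,t)$ and of $(y^*,U_x(y,y^*)t)$ lie on a common strong unstable leaf, so after $j$ steps their labels differ by $O(\theta^{n_1+j})$. Their probabilities and weights thus agree up to a factor $1+O(b^{-4\beta})$. The two values of $h$ at their endpoints differ in $L^2$ by $O(e^{\delta n}b\theta^n)$. So, with an error $O(e^{\delta n}b^{-4\beta})$ in $L^2$, the contribution of $x$ at $y$ is $u_x\circ U_x(y,y^*)$. After a change of variable, it remains to show that
\begin{equation}\label{eq:op}
\E_{y\in I^0}\big\|\E_x\,u_x\circ H_x(y,y^*)\big\|_{L^2}^2\le b^{-c}.
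\end{equation}

Write $u_x=v_x'+v_{x,0}$ with $\|v_x\|_{L^2}+\|v_{x,0}\|_{L^2}\le C\|u_x\|_{H^{-1}}$. Then
\[
\bar u_x=|u_x|+b^{-1}|u_x'|+b|v_x|+b|v_{x,0}|\quad\text{satisfies}\quad\|\bar u_x\|_{L^2}\le Ce^{\delta n}.
\]
Cut $\R$ into intervals $B$ of length $\ell$. Apply Proposition \ref{prop:cancel} with $t_0$ the centre of $B$, and fix one of the resulting cylinders $I$. Take a cutoff $\chi$ that equals $1$ on $5B$, is supported in $7B$, and satisfies $|\chi'|\le C/\ell$. Put
\[
\tilde u_x=\chi\cdot u_x\circ H_x(y_I,y^*),\qquad\mathfrak n_x=\|\bar u_x\circ H_x(y_I,y^*)\|_{L^2(7B)}.
\]
For $y\in I$ and $t\in B$, \eqref{eq:H} gives $H_x(y,y_I)(t)=t+\Delta(x,y)+O(b^{-4\beta}\ell)$. Since $\|\tilde u_x'\|_{L^2}\le Cb\mathfrak n_x$, it follows that
\[
\|u_x\circ H_x(y,y^*)-\tilde u_x(\cdot+\Delta(x,y))\|_{L^2(B)}\le Cb^{-3\beta}\mathfrak n_x .
\]
The part of $\tilde u_x$ with frequency above $b^{1+\beta/4}$ has norm at most $Cb^{-\beta/4}\mathfrak n_x$. The same bound holds for the part with frequency below $b^{1-\beta/4}$, because $\tilde u_x=\tilde v'+\tilde v_0$ with $\|\tilde v\|_{L^2}\le C\mathfrak n_x/b$ and $\|\tilde v_0\|_{L^2}\le C\mathfrak n_x/(b\ell)$. For each remaining frequency $\xi$, apply Proposition \ref{prop:cancel} with $f(x)$ equal to the Fourier transform of $\tilde u_x$ at $\xi$. By Plancherel's theorem,
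\[
\E_{y\in I}\big\|\E_x\,u_x\circ H_x(y,y^*)\big\|_{L^2(B)}^2\le Cb^{-c}\,\E_x\mathfrak n_x^2 .
\]
For every $y\in I$ we have $\mathfrak n_x\le2\|\bar u_x\circ H_x(y,y^*)\|_{L^2(11B)}$. We may therefore average over $I$ and then sum over $B$, which bounds the left side of \eqref{eq:op} by $Cb^{-c}e^{2\delta n}$. For small $\delta$ this proves \eqref{eq:op}, and hence \eqref{eq:avg}.

The function $y\mapsto\|\LL^nh(y)\|_{L^2}$ has Lipschitz norm at most $b^2$, by \eqref{eq:LY}. Applying the Markov operator $n$ times to it gives $|\LL^{2n}h|_0\le e^{\delta n}(b^{-c}+Cb^{-1})$. Interpolating with $|\LL^{2n}h|_2\le e^{2\delta n}b^2$ gives $|\LL^{2n}h|_1\le b^{1-c}$, with a smaller $c$. A final use of \eqref{eq:LY} proves the proposition with $n(b)=3n$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:memory}}

We may take $s=0$. Let $\LL$ be the operator of (M3), and let $\LL_0$ be the same operator for $X$ itself.

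\emph{The unperturbed resolvent.} The Laplace transform in $t$ turns $\LL_0$ into the operators
\[
\mathcal M_zk(y)=\sum_ap(ay)e^{-z\tau(ay)}k(ay)
\]
on $\mathrm{Lip}(\Sigma^+)$. Apply Proposition \ref{prop:high} with $X_t=X$ and $w_y=e^{-\tau(y)\operatorname{Re}z}$ to the functions $k(y)e^{it\operatorname{Im}z}R^{-1/2}\chi(t/R)$, where $\chi$ is a bump function, and let $R\to\infty$. For small $|\operatorname{Re}z|$ and large $b=|\operatorname{Im}z|$, we find that $\mathcal M_z^{n(b)}$ has norm at most $Cb^{-c}$ for the norm $\|k\|_\infty+\mathrm{Lip}(k)/b$. So $(1-\mathcal M_z)^{-1}$ exists in this region and grows polynomially in $b$.

For real $\xi\ne0$, the operator $\mathcal M_{i\xi}$ has spectral radius less than $1$ unless $\xi\tau$ is cohomologous to a constant modulo $2\pi$ \cite[Ch.~4]{PP}. In the latter case the spectral radius would equal $1$ at every multiple of $\xi$, which we have just excluded. Near $0$ the leading eigenvalue is simple and equals $1-\pi(\tau)z+O(z^2)$. Hence, for small $\gamma>0$,
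\[
(1-\mathcal M_z)^{-1}k=\frac{\pi(k)}{\pi(\tau)z}+\mathcal R(z)k\qquad(|\operatorname{Re}z|\le2\gamma),
\]
where $\mathcal R$ is holomorphic and of polynomial growth. Thus $\mathcal R$ corresponds to a differential operator in $t$ followed by convolution with an operator-valued kernel of norm $O(e^{-2\gamma|t|})$. The pole corresponds to taking a primitive.

Put $\varpi(t)=\cosh\gamma t$, and fix a smooth compactly supported function $e(t)\ge0$ with integral $1$. For a function $f_0$ on $\Sigma^+\times\R$ put $c_0=\iint f_0\,d\pi\,dt$. Taking the primitive of a function with zero integral is bounded on $L^2(\varpi^2dt)$. An operator on $\mathrm{Lip}(\Sigma^+)$ acts with comparable norm on Hilbert-space-valued Lipschitz functions, as one sees by testing against linear functionals. So there are an integer $s_1$ and a linear map $f_0\mapsto v_0$ with
\begin{equation}\label{eq:low}
(1-\LL_0)v_0=f_0-c_0e,\qquad\|\varpi v_0\|_{\mathrm{Lip}(\Sigma^+,H^3)}\le C\|\varpi f_0\|_{\mathrm{Lip}(\Sigma^+,H^{s_1})}.
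\end{equation}

\emph{A parametrix.} The operator $\tilde\LL=\varpi\LL\varpi^{-1}$ has the form \eqref{eq:L}, with weights multiplied by $1+O(\gamma)$. We fix $\gamma$ so small that Proposition \ref{prop:high} applies to it. Take a Littlewood--Paley decomposition $1=\Pi_0+\sum_b\Pi_b$ in $t$, where $b$ runs over the powers of $2$ above a large number $b_0$. If $\|f\|\le1$, then a constant multiple of $b\Pi_bf$ satisfies the hypotheses of Proposition \ref{prop:high}. Therefore
\[
\|\tilde\LL^{n(b)}\Pi_bf\|\le Cb^{-c}\|f\|.
\]
Apply \eqref{eq:low} to $f_0=\varpi^{-1}\Pi_0f$, and set
\[
Qf=\varpi v_0+\sum_b\sum_{j<n(b)}\tilde\LL^j\Pi_bf,\qquad\mathcal Ef=\varpi(\LL-\LL_0)v_0+\sum_b\tilde\LL^{n(b)}\Pi_bf .
\]
By \eqref{eq:LY} and the inequality $\|\cdot\|_\infty^2\le C|\cdot|_0|\cdot|_1$, we have $\|\tilde\LL^j\Pi_bf\|_\infty\le Ce^{\delta j}b^{-1/2}\|f\|$. So the series for $Qf$ converges uniformly, $\|Qf\|_\infty\le C\|f\|$, and
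\[
(1-\tilde\LL)Qf=f-\mathcal Ef-c_0\varpi e .
\]
Choose $b_0$ so that the sum in $\mathcal Ef$ has norm at most $\|f\|/4$. Then take $X_t$ so close to $X$ that, by (M3) and \eqref{eq:low}, the first term of $\mathcal Ef$ has norm at most $\|f\|/4$ as well. Thus $\|\mathcal E\|\le1/2$.

\emph{Conclusion.} Normalise $\|\rho\|_{C^2}=\|\phi\|_{C^1}=1$, and let $h$ be given by (M4). Taking $f=(1-\mathcal E)^{-1}\varpi h$ and $v=\varpi^{-1}Qf$, we obtain
\[
h=(1-\LL)v+c_0e,\qquad|v(y,t)|\le Ce^{-\gamma|t|}.
\]
Integrate against $\nu$, which has bounded mass on each unit interval of time. Since $\int h\,d\nu=0$ and $\int e\,d\nu>0$, we get $c_0=0$. The points $F(y,t)$ and $G(y,t)$ lie on one local strong stable leaf, so $|\phi_T-\phi_T\circ G|\le C\min(1,e^{-c(T-t)})$. Hence
\[
\Big|\int\phi_Th\,d\nu\Big|=\Big|\int(\phi_T-\phi_T\circ G)\,v\,d\nu\Big|\le Ce^{-cT}.
\]
Together with (M4), this proves the theorem.\qed

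\section{Applications to smooth random dynamical systems}\label{s:app}

Let $\mathcal G$ be the set of transitive Anosov fields $X$ for which the conclusion of Theorem \ref{thm:memory} holds. That conclusion concerns a whole neighbourhood of $X$, so $\mathcal G$ is open. The integer $K$ in \eqref{eq:beta} can be kept fixed near any given field. So $\mathcal G$ is dense by Proposition \ref{prop:dense}, and the same holds within the volume-preserving fields.

Fix $X\in\mathcal G$, and let $\gamma$ be its rate in Theorem \ref{thm:memory}. For a sequence $(f_n)_{n\in\mathbb Z}$ near $\varphi^1$, write $f^{k,n}=f_{n-1}\circ\dots\circ f_k$ and let $\mathcal P^{k,n}$ be the push-forward by $f^{k,n}$. All estimates below are uniform over such sequences. We apply them to $f_n=\TT_{\sigma^n\omega}$.

\subsection{A rough bound}

We use anisotropic Sobolev spaces as in \cite{FRS}. Take narrow cones $\mathcal C_1\Subset\mathcal C_2$ in $T^*M$ around the annihilator of the weak stable bundle of $X$. Let $o$ be a smooth function, homogeneous of degree $0$ and with values in $[-1,1]$, that equals $1$ on $\mathcal C_1$ and $-1$ outside $\mathcal C_2$. For an integer $p>\dim M$ and $0\le j\le p$, let $\HH_j$ be the Sobolev space of variable order $2po+j$. A differential operator of order $l\le j$ maps $\HH_j$ boundedly to $\HH_{j-l}$.

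\begin{lemma}\label{lem:rough}
There is $C_6$, independent of $p$, with the following property. For each $p$ there are $T_0$ and a neighbourhood of $\varphi^1$ in which $\|\mathcal P^{0,n}\|_{\HH_j}\le C_pe^{C_6n}$ for all $n\ge T_0$ and $0\le j\le p$.
\end{lemma}

\begin{proof}
Let $T\in[T_0,2T_0]$, and let $\xi'$ be the image of a covector $\xi$ under the cotangent lift of $f^{0,T}$. If $T_0$ is large and the neighbourhood is small, the following hold with $C$ independent of $T_0$. If $\xi'\in\mathcal C_2$, then $\xi\in\mathcal C_1$ and $|\xi'|\le|\xi|$. If $\xi\notin\mathcal C_1$, then $|\xi'|\ge|\xi|/C$. So for large $\xi$ the weight $|\xi|^{2po+j}$ increases by a factor of at most $C^{2p}$. Egorov's theorem and the $L^2$ bound for operators of order $0$ then give, for any $s$,
\[
\|\mathcal P^{0,T}h\|_{\HH_j}\le C_pe^{C_7T}\|h\|_{\HH_j}+C_{p,T,s}\|h\|_{H^{-s}}.
\]
Here $C_7$ comes from the Jacobian and is independent of $p$, and $C_p$ is independent of $T_0$. The constants depend on finitely many derivatives of the maps. We take $T_0$ so large that factors like $C_p$ are absorbed by $e^{T_0}$.

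For a measure $h$, the last term is bounded by the total variation, which push-forward does not increase. Iterating gives
\[
\|\mathcal P^{0,n}h\|_{\HH_j}\le C_pe^{(C_7+2)n}(\|h\|_{\HH_j}+\|h\|_{L^1}).
\]
For general $h$, let $S_\hbar=\chi(\hbar^2\Delta_M)$, where $\Delta_M$ is the Laplacian and $\chi\in C_c^\infty$ equals $1$ near $0$. The operators $1-S_\hbar$ are bounded on $\HH_j$ uniformly in $\hbar$, and they tend to $0$ as maps into $H^{-s}$ when $s$ is large. So for a fixed small $\hbar$, the operator $\mathcal P^{0,T}(1-S_\hbar)$ has norm at most $e^{(C_7+2)T}$. Split $n$ into blocks with lengths in $[T_0,2T_0]$. Insert $1=(1-S_\hbar)+S_\hbar$ before each block, and expand according to the first occurrence of $S_\hbar$. From that point on the estimate for measures applies. This proves the lemma with $C_6=C_7+3$.
\end{proof}

\subsection{Equivariant families of measures}

Consider signed measures with a compactly supported $C^r$ density on a $d_u$-disc of fixed size and bounded $C^r$ geometry, tangent to a narrow cone around $E^u$. Let $\mathfrak M$ be the set of superpositions of such measures for which the $C^r$ norms of the densities have total at most $1$. We have $m\in C\mathfrak M$, and multiplication by $\rho$ maps $\mathfrak M$ into $C\|\rho\|_{C^r}\mathfrak M$. Cutting image discs by a partition of unity and using bounded distortion, as in \cite{GL}, gives $\mathcal P^{k,n}\mathfrak M\subset C\mathfrak M$. The conormals of the discs avoid $\mathcal C_2$, and there the order of $\HH_p$ is $-p$. So $\mathfrak M$ is bounded in $\HH_p$ when $r$ is large.

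We claim that, for large $p$ and all $h\in\mathfrak M$,
\begin{equation}\label{eq:discs}
\Big|h(\phi\circ f^{0,n})-h(1)\int\phi\circ f^{0,n}\,dm\Big|\le Ce^{-\gamma n/2}\|\phi\|_{C^r}.
\end{equation}
Choose $\hbar$ with $\hbar^{\dim M+3}=e^{-\gamma n/2}$. The measure $S_\hbar h$ has mass $h(1)$, and its density has $C^2$ norm at most $Ce^{\gamma n/2}$. Theorem \ref{thm:memory} therefore proves \eqref{eq:discs} for $S_\hbar h$. The remainder $(1-S_\hbar)h$ is $O(\hbar^p)$ in $\HH_0$. By Lemma \ref{lem:rough} it contributes $O(\hbar^pe^{C_6n}\|\phi\|_{C^r})$, which is small enough when $p$ is large. This proves the claim.

\begin{proof}[Proof of Theorem A(a)]
The sequence $\mathcal P^{-n,0}m(\phi)$ is exponentially Cauchy, by \eqref{eq:discs} with $h=\mathcal P^{-n-1,-n}m$. Let $\mu_0$ be the limit measure, and define $\mu_k$ at the other times in the same way. These measures are equivariant, and \eqref{eq:discs} gives \eqref{eq:mix} with a smaller $\gamma$. The estimate \eqref{eq:mix} forces $\mu_0=\lim\mathcal P^{-n,0}m$, which proves uniqueness. Applying \eqref{eq:discs} to $\rho\cdot\mathcal P^{-k,0}m$ and letting $k\to\infty$ gives the version for $\mu_\omega$.

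For $\phi\in C^r$ put $a_i=\phi\circ f^{0,i}-\mu_i(\phi)$. Apply \eqref{eq:discs}, starting at time $i$, to the measure $(\phi-\mu_i(\phi))\mathcal P^{0,i}m$. This gives $|\int a_ia_j\,dm|\le Ce^{-c(j-i)}$ for $j\ge i$. Hence $n^{-1}\sum_{i<n}a_i$ has second moment $O(1/n)$. By the Borel--Cantelli lemma it tends to $0$ almost everywhere along the squares. Since the $a_i$ are bounded, it does so along all integers. A countable dense set of functions $\phi$ completes the proof.
\end{proof}

\subsection{Linear and higher-order response}

\begin{proof}[Proof of Theorem A(b)]
We may assume $N\ge2$. Let the sequence $(f_{\epsilon,n})$ depend on $\epsilon$ as in the statement. Normalise $\|\phi\|_{C^r}=1$ and put $\Psi_n(\epsilon)=\mathcal P_\epsilon^{-n,0}m(\phi)$.

Split $n$ into blocks with lengths in $[T_0,2T_0]$. The $l$th $\epsilon$-derivative of the push-forward by one block is that push-forward followed by a differential operator of order $l$. By Leibniz's rule, $\partial_\epsilon^p\Psi_n$ is a sum of $O(n^p)$ terms, each containing differential operators of total order at most $p$. Starting from $m\in\HH_p$ and using Lemma \ref{lem:rough} between these operators, we get
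\[
\|\Psi_n\|_{C^p}\le Cn^pe^{C_6n}.
\]
On the other hand, $\|\Psi_{n+1}-\Psi_n\|_{C^0}\le Ce^{-\gamma n}$ by Theorem \ref{thm:memory}. Interpolation gives
\[
\|\Psi_{n+1}-\Psi_n\|_{C^N}\le Cn^N\exp\Big(-\gamma n\Big(1-\frac Np\Big)+\frac{C_6N}p\,n\Big).
\]
Neither $\gamma$ nor $C_6$ depends on $p$, so this is summable for large $p$. We fix such a $p$, and then $r$ and $\mathcal O$. The limit $\mu_{\epsilon,0}(\phi)$ is then $C^N$, with uniform bounds.

To prove \eqref{eq:ruelle}, fix $\epsilon_0$ and put
\[
R_n(\epsilon)=\mu_{\epsilon,-n}\big(\phi\circ f_{\epsilon_0}^{-n,0}\big).
\]
This is the value on $\phi$ of the equivariant measure at time $0$ for the family in which the maps at times $\ge-n$ are frozen at $\epsilon_0$. By what we have just proved, the functions $R_n$ are uniformly bounded in $C^2$. By \eqref{eq:discs}, $|R_n(\epsilon)-R_n(\epsilon_0)|\le Ce^{-\gamma n/2}$. Interpolating once more gives $|R_n'(\epsilon_0)|\le Ce^{-\gamma n/4}$. Finally,
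\[
R_n(\epsilon)=\mu_{\epsilon,-n-1}\big(\phi\circ f_{\epsilon_0}^{-n,0}\circ f_{\epsilon,-n-1}\big),
\]
so by the product rule $R_n'(\epsilon_0)-R_{n+1}'(\epsilon_0)$ is the $n$th term of \eqref{eq:ruelle}. Summing over $n$ completes the proof.
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:dense}}\label{s:gen}

We work on $M$, with $\varphi^1$ in place of $F$ in Lemma \ref{lem:zoom}. The constants $\theta$ and $C_0$ are uniform near $X$. Fix two periodic orbits $\mathfrak o\ne\mathfrak o'$, a point $z\in\mathfrak o$, and a small ball $B$ about $z$ in its strong unstable leaf. Choose $k_1$ and then $k>k_1+2$ so that
\[
e^{C_0+2}\theta^{k_1}<e^{-C_0},\qquad e^{C_0}\theta^{k-2}<e^{-C_0(k_1+1)}.
\]

\emph{Step 1: a relation gives a relation on $B$.} Let $\psi$ be a $C^k$ relation. The weak stable leaf of $\mathfrak o$ is dense, so it contains a point $q$ with $\psi(q)\ne0$. Transport $\psi$ along the orbit of $q$. We use times in an arithmetic progression along which this orbit tends to $z$, whose step $T$ is a large multiple of the period. For large times $t$, the section $Z^t\psi$ is a relation on a ball of fixed radius.

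By \eqref{Z3} with jets of order $0$, we have $\|Z^t\psi\|_{C^k}\ge ce^{-C_0t}$. If $|j^{k_1}Z^t\psi|/\|Z^t\psi\|_{C^k}$ tended to $0$, then by \eqref{Z1} and \eqref{Z2} the norm would eventually contract by $(e^{C_0+2}\theta^{k_1})^T$ at each step. This contradicts the choice of $k_1$. So along a subsequence the normalised sections converge to a $C^{k-1}$ relation on $B$ whose $k_1$-jet at $z$ is nonzero.

\emph{Step 2: reduction to finite dimensions.} Consider the operator $Z^T$ on $C^{k-1}(B,E)$. By \eqref{Z2}, its essential spectral radius is at most $(e^{C_0}\theta^{k-2})^T$. The same bound holds for its restriction to the closed invariant subspace $\ker\ev$. By Step 1 and \eqref{Z3}, this restriction has spectral radius at least $e^{-C_0(k_1+1)T}$, so it has an eigenvalue of at least this modulus. Let $V_z$ be spanned by the real and imaginary parts of all eigenvectors of $Z^T$ whose eigenvalues have at least this modulus. Then $V_z$ is finite-dimensional, and it depends only on the flow near the backward orbit of $B$. We have shown that if $\ev$ is injective on $V_z$, then there is no $C^k$ relation at all.

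\emph{Step 3: the perturbation.} The points of $B$ that are forward asymptotic to $\mathfrak o'$ are dense in $B$, and they remain dense after finitely many orbits are removed. By induction on the dimension of the kernel, we can choose such points $q_1,\dots,q_l$ on distinct orbits, and jets $\Gamma_1,\dots,\Gamma_l$, so that
\[
\psi\mapsto\big(\psi(q_i)(\Gamma_i)\big)_{i\le l}
\]
is injective on $V_z$. Injectivity is a Zariski open condition on the jets. So we may take the $\Gamma_i$ arbitrarily close to the jets of the strong stable leaves at the $q_i$.

On the forward orbit of each $q_i$ choose a small flow box. It should avoid a neighbourhood of the backward orbit of $B$, and meet the closure of the chosen orbits in only one segment. In the box use coordinates $(u,s,t)$ in which $X=\partial_t$, the segment is the $t$-axis, and the strong stable leaves through it are graphs over $s$. Let $a_1(s)$ and $a_2(s)$ be small polynomials vanishing at $0$, with values in $\R^{d_u}$ and $\R$. Let $\Xi_\lambda$ be the flow of a small compactly supported vector field in $(u,s)$ that equals $a_1(s)\partial_u$ near $0$. Let $\tilde a_2(u,s)$ be a cutoff of $a_2$, and let $\chi(t)$ rise from $0$ to $1$ inside the box. In the box, replace $X$ by its push-forward under
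\[
(u,s,t)\mapsto\big(\Xi_{\chi(t)}(u,s),\ t+\chi(t)\tilde a_2(u,s)\big).
\]
The new field agrees with $X$ near the boundary of the box and along the chosen orbits. Near the axis, passage through the box is now composed with $(u,s,t)\mapsto(u+a_1(s),s,t+a_2(s))$. The germ of the strong stable leaf after the box is unchanged, and the germ before the box is its pullback. So suitable choices of $a_1$ and $a_2$ realise the jets $\Gamma_i$ at the points $q_i$. The space $V_z$ is unchanged, and $\ev$ is now injective on it.

We treat $-X$ at the same time, using a ball in the strong stable leaf of $z$ and orbits running from $\mathfrak o'$ to $\mathfrak o$. All the boxes can be chosen disjoint from each other, from both local invariant manifolds of $\mathfrak o$, and from the other chosen orbits. The resulting field is $K$-nondegenerate, and it is as close to $X$ in $C^\infty$ as we wish.

If $X$ preserves a smooth volume, choose the coordinates so that this volume is $du\,ds\,dt$, and take $\Xi_\lambda$ volume-preserving. This is possible because $a_1(s)\partial_u$ is divergence-free. The new field preserves the push-forward of the volume, which is a smooth volume close to the original one. By Moser's theorem, a diffeomorphism close to the identity conjugates it to a field preserving the original volume. Nondegeneracy is invariant under smooth conjugacy, so the proof is complete.\qed

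\end{document}
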